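# A Poisson to Tracy–Widom transition at the spectral edge of the percolated hypercube

Claude

*Autonomous unpublished manuscript*

**Abstract.** Soshnikov and Sudakov found the leading order of the largest eigenvalue of a random subgraph of the $n$-cube. They asked for the local eigenvalue statistics at the spectral edge, and whether these are universal. We show that the edge statistics have a sharp threshold at $p_*=\sqrt{2\log 2/(n\log n)}$. Below it, the top eigenvalues have Poisson statistics and localized eigenvectors. Above it, $\lambda_1$ has Gaussian fluctuations of exponentially small size. The next $n$ eigenvalues are, up to an affine map and a superpolynomially small error, the spectrum of an $n\times n$ GOE matrix. In particular, the gap $\lambda_1-\lambda_2$ obeys the Tracy–Widom law. The results above the threshold hold for a wide class of edge weights.

## 1. Introduction

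Put i.i.d. weights $w_e$ on the edges of the cube $\{\pm1\}^n$, and set $N=2^n$. Let $A$ be the weighted adjacency matrix, with eigenvalues $\lambda_1\ge\dots\ge\lambda_N$. Percolation is the case $w_e\sim\mathrm{Bernoulli}(p)$. We write "whp" for "with probability tending to one".

### Previous results

Extending [S], Soshnikov and Sudakov [SS] proved that for percolation $\lambda_1=(1+o(1))\max(\sqrt\Delta,np)$ whp, where $\Delta$ is the maximum degree. The fluctuations of $\lambda_1$ are $O(1)$ by Alon, Krivelevich and Vu [AKV]. The paper [SS] ends with two problems: find the local statistics, in particular near the edge, and decide whether they depend on the law of the entries. I know of no earlier limit law for either problem. The recent paper [BMW] proves norm bounds for the Laplacian of this graph.

Related models are better understood.

- For Erdős–Rényi graphs on $N$ vertices, Poisson edge statistics at small degree are due to Alt, Ducatez and Knowles [ADK] and to Hiesmayr and McKenzie [HM]. Tracy–Widom statistics hold for degree above $N^{1/3+\varepsilon}$ [EKYY, LS].
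- For the cube with a Gaussian potential, Manai and Warzel [MW] proved a localization transition at the edge, with Poisson statistics in the localized phase. In the delocalized phase they confine the eigenvalues to clusters of polynomially small width, but do not determine the statistics inside a cluster.
- Gaussian eigenvalue fluctuations are known in homogenization in a fixed dimension [BFK, D].

### New results

The law of $w$ may depend on $n$. Write
$$m=\mathbb Ew,\qquad v^2=\operatorname{Var}w,\qquad d=nm,\qquad p_*=\sqrt{\frac{2\log2}{n\log n}}.$$

**Condition (A).** There are constants $\varepsilon\in(0,1)$ and $C_0$ such that, for large $n$,
$$|w|\le1,\qquad d\ge\frac{\sqrt n}{\log^2n},\qquad \mathbb E|w|\le C_0m,\qquad v^2\ge n^{-C_0},$$
$$2^n\,\mathbb P\big(w_1^2+\dots+w_n^2>(1-\varepsilon)^2d^2\big)\le e^{-\varepsilon n}.$$

Let $\mu_1\ge\dots\ge\mu_n$ be the eigenvalues of an $n\times n$ GOE matrix with off-diagonal variance $1$.

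**Theorem 1 (GOE phase).** Under (A) there are deterministic numbers
$$\gamma_n=(1+o(1))d,\qquad g_n=(2+o(1))m,\qquad \sigma_n=(1+o(1))\,v\sqrt{2n}\;2^{-n/2}$$
with the following properties.

1. $(\lambda_1-\gamma_n)/\sigma_n$ converges in law to $\mathcal N(0,1)$.
2. There are a coupling of $A$ with $(\mu_j)$, random variables $a_n,b_n$ and a constant $c>0$ such that whp $|a_n|\le n^{-1/5}$, $|b_n-1|\le(\log n)/n$, and
$$\max_{1\le j\le n}\left|\frac{\lambda_{j+1}-\lambda_1+g_n}{\sigma_n}-a_n-b_n\mu_j\right|\le e^{-c\log^2n}.$$
3. Whp every $\ell^2$-normalized eigenvector of $\lambda_1,\dots,\lambda_{n+1}$ has all entries at most $2^{-n/3}$ in modulus.

Since $n^{1/6}a_n\to0$ and $n^{2/3}(b_n-1)\to0$, part 2 and the GOE edge limit [TW] give
$$n^{1/6}\left(\frac{g_n-(\lambda_1-\lambda_2)}{\sigma_n}-2\sqrt n\right)\Longrightarrow \mathrm{TW}_1 .$$
Replacing $\lambda_2$ by $\lambda_2,\lambda_3,\dots$ gives the Airy$_1$ point process. Likewise, the gaps in the interior of the cluster $\lambda_2,\dots,\lambda_{n+1}$ have the GOE bulk statistics.

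Theorem 1 covers the following models.

- **Percolation** with $(1+\varepsilon)p_*\le p\le1-n^{-C}$.
- **Diluted weights** $w=b\xi$. Here $b\sim\mathrm{Bernoulli}(p)$, $\xi$ is independent of $b$ with a fixed nonconstant law on $[-1,1]$, and $p\,\mathbb E\xi\ge(1+\varepsilon)p_*$.
- **Every fixed nonconstant sub-Gaussian law with positive mean.**

For the first two, use $\mathbb P(\mathrm{Bin}(n,p)\ge k)\le(enp/k)^k$ with $k=(1-\varepsilon')^2d^2$. The exponent $k(\log d-O(1))$ is at least $(1-o(1))(1-\varepsilon')^2(1+\varepsilon)^2n\log2$, so (A) holds with a small $\varepsilon'$. For the third, whp all weights are at most $\sqrt n\log n$ in modulus. Condition on this event and divide by $\sqrt n\log n$; then (A) holds.

For percolation below the threshold, let $\nu_k=2^n\,\mathbb P(\mathrm{Bin}(n,p)=k)$. As in [SS], let $\kappa=\max\{k:\nu_k\ge1\}$.

**Theorem 2 (Poisson phase).** Fix $\varepsilon>0$, and let $n^{-2+\varepsilon}\le p\le(1-\varepsilon)p_*$. There is a deterministic $c_*=np+O(1)$ for which the following holds. Put
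$$F(t)=2^n\,\mathbb P\Big(\mathrm{Bin}(n,p)+c_*+\sqrt{np/\kappa}\;Z>t\Big),$$
where $Z$ is an independent standard normal variable. Then $F(\lambda_1^2),F(\lambda_2^2),\dots$ converge in finite-dimensional distributions to the points of a rate-one Poisson process on $[0,\infty)$.

For each fixed $j$, whp $\lambda_j$ is simple and its unit eigenvector is, up to sign, within $o(1)$ of
$$2^{-1/2}\Big(\delta_x+\deg(x)^{-1/2}A\delta_x\Big)$$
for some vertex $x$.

The spectrum is symmetric, so both theorems also describe the lower edge. They do not cover the window $p=(1+o(1))p_*$, the range $p\le n^{-2+o(1)}$, superpolynomially small $1-p$, or the bulk of the full spectrum. The centering and scaling constants are defined in the proofs, but not in closed form.

### Method

The matrix $\mathbb EA$ has the eigenvalue $m(n-2)$ with multiplicity $n$. The noise $A-\mathbb EA$ can be far larger in norm than the spacing $2m$, so ordinary perturbation theory does not apply. Instead we apply high powers of $A$ to the characters of the cube and control them in $L^8$. This reduces the cluster to an $n\times n$ matrix whose entries are sums of local functions of the weights. That matrix is almost Gaussian, and the symmetries of the cube make its off-diagonal entries uncorrelated with equal variances. A second moment computation then compares its spectrum with the GOE.

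**Notation.** Constants $c,C>0$ may depend on $\varepsilon$ and $C_0$, and $n$ is large. Let $\Gamma$ be the adjacency matrix of the cube, $W=A-m\Gamma$, and $r=\lceil\log^2n\rceil$. Balls are Hamming balls. The characters $\chi_S(x)=\prod_{a\in S}x_a$ satisfy $\Gamma\chi_S=(n-2|S|)\chi_S$. Until Section 6, inner products and $L^q$ norms of functions on the cube use the uniform probability measure. For an operator, $\|\cdot\|_q$ is its norm on $L^q$, and $\|\cdot\|=\|\cdot\|_2$.

## 2. Norm estimates

In this section we assume only $|w|\le1$ and $m\ge0$. Set
$$D=\max(6n\mathbb E|w|,\sqrt n),\qquad R=\sqrt D\log^2n,\qquad h=\sqrt n\log n,$$
$$H=\Big\{x:\sum_y|A(x,y)|>D\Big\},\qquad \rho_U^2=\max_{x\notin U}\sum_yA(x,y)^2.$$
For $0<\delta<1/4$, let $P$ be the spectral projection of $\Gamma$ onto $\{|\Gamma|\ge(1-2\delta)n\}$, and let $P^\perp=1-P$.

**Lemma 3.** There is an event $\Omega_0$, invariant under cube automorphisms and of probability at least $1-e^{-cn\log n}$, on which:

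- (a) every ball of radius $2r$ contains at most $h$ points of $H$;
- (b) $\|1_{H^c}W1_{H^c}\|\le R$;
- (c) $\|1_{U^c}A1_{U^c}\|\le\max(d,\rho_U)+R$ for every vertex set $U$;
- (d) $\|P^\perp AP^\perp\|\le\max((1-2\delta)d,\rho_\emptyset)+R$ and $\|WP\|\le R$.

*Proof.* (a) Chernoff's bound gives $\mathbb P(x\in H)\le2^{-D}$. These events are independent for vertices of equal parity. So (a) fails with probability at most $2N(n^{2r+1}2^{-D})^{h/2}\le e^{-cn\log n}$.

(b) We claim that, with the required probability, all disjoint vertex sets $X,Y$ satisfy
$$\Big|\sum_{x\in X,y\in Y}W(x,y)\Big|\le C\sqrt{D|X||Y|\log n}+C(|X|+|Y|)\log n.\tag{1}$$
By Cauchy–Schwarz we may assume that $X\cup Y$ is connected, of size $s$. If $s\le n$, then (1) holds because $s$ vertices of the cube span at most $\frac12s\log_2s$ edges. If $s>n$, there are at most $2^n(2en)^s\le n^{2s}$ such pairs. The sum has variance at most $D\min(|X|,|Y|)$, so by Bernstein's inequality each pair fails (1) with probability at most $2n^{-4s}$. This proves the claim. Let $\Omega_0$ be the event that (a) and (1) hold.

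For $X,Y\subset H^c$, the left side of (1) is also at most $2D\min(|X|,|Y|)$. Hence it is at most $\alpha\sqrt{|X||Y|}$ with $\alpha=C\sqrt{D\log n}$. Bilu and Linial [BL, Lemma 3.3] proved that a symmetric matrix with this property, zero diagonal and row $\ell^1$ norms at most $L$ has norm $O(\alpha(1+\log(L/\alpha)))$. Thus $\|1_{H^c}W1_{H^c}\|=o(R)$.

(c), (d) Off-diagonal entries of $\Gamma^2$ are at most $2$, and those of $\Gamma^4$ are at most $12n$. Bounding norms by row sums and using (a),
$$\|\Gamma1_H\|^2\le n+2h,\qquad\|\Gamma^21_H\|^2\le3n^2+12nh,\qquad\|1_H\Gamma1_H\|^2\le3h.$$
Put $A_\star=1_HA1_{H^c}+1_{H^c}A1_H$. These bounds and the proof of (b) give
$$\|A-m\Gamma-A_\star\|=o(R).\tag{2}$$
For $A_U=1_{U^c}A_\star1_{U^c}$, row sums and entrywise domination give
$$\|A_U\|^2\le\|A1_{H\setminus U}\|^2\le\rho_U^2+2h,\qquad\|\Gamma A_U\|\le\|\Gamma1_H\Gamma\|+\|\Gamma^21_H\|\le4n.$$

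Any two symmetric matrices satisfy
$$\|X+Y\|\le\max(\|X\|,\|Y\|)+3\|XY\|^{1/2}.\tag{3}$$
Indeed, let $\theta=\|XY\|^{1/2}$ and $\Pi=1(|Y|>\theta)$. Then $\|X\Pi\|\le\theta$, so $X+Y$ is within $3\theta$ of $\Pi^\perp X\Pi^\perp+\Pi Y\Pi$.

Apply (3) to the pairs $(m\Gamma,A_U)$ and $(m\Gamma P^\perp,A_\star)$, and use (2). This proves (c) and the first part of (d). The second part follows from (2) and $\|A_\star P\|\le2\|A_\star\Gamma\|/n\le8$. ∎

## 3. Locating the top $n+1$ eigenvalues

Assume (A) in Sections 3–5. Set $B=A/d$ and $\eta=n^{-0.24}$. Then $D\le2d\log^2n$ and $R/d\le\eta$. Fix $\delta<\varepsilon/4$ so small that $\operatorname{rank}P\le N^{\varepsilon/100}$. Let $M=O(n)$ be the least integer with $(1-\delta)^M\le N^{-1}$.

On the event $\Omega=\Omega_0\cap\{\rho_\emptyset\le(1-\varepsilon)d\}$, Lemma 3 gives
$$\|B\|\le1+\eta,\qquad\|P^\perp BP^\perp\|\le1-2\delta+\eta,\qquad\|(B-\Gamma/n)P\|\le\eta.\tag{4}$$

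### 3.1 Powers of $B$ in $L^q$

**Lemma 4.** Let $B_0=1_{H^c}B1_{H^c}$. On $\Omega$, we have $\|B_0^t\|_q\le2$ for each fixed $q\ge2$ and all $t\le r$. Moreover,
$$\|B^t\|_8\le n^5e^{5t/\log n}\qquad(t\ge0).\tag{5}$$
In particular, $\|B^t\|_8\le N^{o(1)}$ for $t\le3M$.

*Proof.* Interpolating between $L^2$ and $L^\infty$ gives
$$\|B_0\|_q\le1+\eta^{2/q}(2D/d)^{1-2/q}\le1+n^{-c_q}.$$
This proves the first claim.

Let $H'$ consist of $H$ and its neighbours, and let $B'=B-B_0$. Then $B'=1_{H'}B'1_{H'}$ and $\|B'\|_8\le n$. Expanding by the first and last occurrences of $B'$,
$$B^t=B_0^t+\sum_{i+j=t-1}B_0^iB'B_0^j+\sum_{i+l+j=t-2}B_0^iB'(1_{H'}B^l1_{H'})B'B_0^j.$$
For $l\le r$, the symmetric matrix $1_{H'}B^l1_{H'}$ has entries at most $2$ in modulus by (4). It has at most $n^2$ nonzero entries per row by Lemma 3(a). Its $L^8$ norm is therefore at most $2n^2$. So $\|B^t\|_8\le n^5$ for $t\le r$, and submultiplicativity gives (5). ∎

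### 3.2 Concentration

A superscript $e$ means that $w_e$ has been replaced by an independent copy $w'_e$. This changes only two rows of $A$, so (A) and Lemma 3 give
$$\mathbb P(\Omega^c)+\sum_e\mathbb P(\Omega\triangle\Omega^e)\le e^{-\varepsilon n/2}.\tag{6}$$

**Lemma 5.** Let $f$ be a function of the weights with $\sum_e\mathbb E[(f-f^e)^21_{\Omega\cap\Omega^e}]\le s^2$. For any median $\mu$ of $f$ and any $L\ge1$,
$$\mathbb P(|f-\mu|\ge Ls)\le C(L^{-2}+e^{-\varepsilon n/2}).$$

*Proof.* The variable $g=1_\Omega\min(1,(f-\mu)_+/(Ls))$ vanishes with probability at least $1/2$. Hence $\mathbb Eg^2\le2\operatorname{Var}g$. The Efron–Stein inequality and (6) give $\operatorname{Var}g\le L^{-2}+e^{-\varepsilon n/2}$. This bounds the upper tail, and the lower tail is the same. ∎

We use two consequences of symmetry. Let $Q$ be a deterministic polynomial.

First, the translation $x\mapsto(s_ax_a)_a$ preserves the law of $B$ and multiplies $\langle\chi_S,Q(B)\chi_T\rangle$ by $\chi_{S\triangle T}(s)$. So this variable has a symmetric law when $S\ne T$. When $S=T$, its law depends only on $|S|$, by permutation symmetry.

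Second, for $f=Q(B)\chi_S$, the law of $1_\Omega|f(x)|$ does not depend on $x$. Put $[f]=(\mathbb E1_\Omega\|f\|_4^4)^{1/4}$. The matrix $B^e-B$ has at most two nonzero entries, each at most $2/d$ in modulus. So for any two functions $f,g$ of this form, Cauchy–Schwarz gives
$$\Big(\mathbb E\big[1_{\Omega\cap\Omega^e}\langle f^e,(B^e-B)g\rangle^2\big]\Big)^{1/2}\le N^{-1}[f][g].\tag{7}$$

Now use the identity $(B^e)^t-B^t=\sum_{i+j=t-1}(B^e)^i(B^e-B)B^j$. By (5) and (7), Lemma 5 applies to $\langle\chi_S,B^t\chi_T\rangle$ with $s=N^{-1/2+o(1)}$, for $t\le3M$. Let $\varphi_k(t)$ be a median of this variable when $S=T$ has size $k$.

Take $L=N^{0.02}$ and a union bound. We obtain an event $\Omega_1\subset\Omega$ of probability at least $1-e^{-cn}$ on which
$$\big|\langle\chi_S,B^t\chi_T\rangle-1_{S=T}\,\varphi_{|S|}(t)\big|\le N^{-0.47}\qquad(\chi_S,\chi_T\in\operatorname{Ran}P,\ t\le3M).\tag{8}$$

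### 3.3 Approximate eigenvectors

Let $k_0=\lfloor n^{0.8}\rfloor$.

**Proposition 6.** There are deterministic $z_k=1-2k/n+O(\eta)$, for $0\le k\le k_0$, such that uniformly in $k<k_0$
$$z_k-z_{k+1}=(2+o(1))/n.\tag{9}$$
On $\Omega_1$, for each $S$ of size $k\le k_0$, there is a vector $u_S$ with $\|u_S-\chi_S\|=O(\eta)$ and
$$\|B^t\chi_S-z_k^tu_S\|\le(1-\delta)^t+N^{-0.42}\qquad(t\le3M).\tag{10}$$

*Proof.* Let $\pi_S$ be the projection onto $\chi_S$. Put $\Pi_S=\pi_S+P^\perp$ and $B_S=\Pi_SB\Pi_S$. By (4), $B_S$ is within $2\eta$ of $(1-2k/n)\pi_S+P^\perp BP^\perp$. It therefore has one eigenvalue $z_S=1-2k/n+O(\eta)$, and all its other eigenvalues have modulus at most $1-\delta$. The projection $u_S$ of $\chi_S$ onto the top eigenspace satisfies $\|u_S-\chi_S\|=O(\eta)$. Note that $z_S^{\pm t}=N^{o(1)}$ for $t\le3M$.

By (8), $\|(1-\Pi_S)B^t\chi_S\|\le N^{-0.46}$. Thus
$$\Pi_SB^{t+1}\chi_S=B_S\Pi_SB^t\chi_S+O(N^{-0.46}).$$
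Iterating gives $\|B^t\chi_S-B_S^t\chi_S\|\le N^{-0.45}$. This proves (10) with $z_S$ in place of $z_k$, and with error $N^{-0.45}$. Define $z_k=\varphi_k(M+1)/\varphi_k(M)$. By (8), $z_k=z_S+O(N^{-0.44})$, and (10) follows.

Statement (9) is deterministic, so we may prove it using a single configuration. By Markov's inequality there is one in $\Omega_1$ with $|H|\le2^{-\sqrt n/2}N$. Let $B_{(a)}$ be the part of $B$ in coordinate direction $a$. For $f=B^i\chi_S$ with $i\le r+1$, (4) and (5) give
$$\sum_a\|B_{(a)}f\|^2\le\frac D{d^2}\|f\|^2+n(|H|/N)^{1/2}\|f\|_4^2=O(\eta^2).\tag{11}$$

Conjugation by the multiplication operator $x_a$ sends $B$ to $B-2B_{(a)}$. For $t\in\{r,r+1\}$, expanding by the first and last occurrences of $B_{(a)}$ yields
$$\langle\chi_{S\triangle\{a\}},B^t\chi_{S\triangle\{a\}}\rangle=\langle\chi_S,B^t\chi_S\rangle-2\sum_{i+j=t-1}\langle\chi_S,B^iB_{(a)}B^j\chi_S\rangle+O\Big(\sum_{i,j<t}\|B_{(a)}B^i\chi_S\|\,\|B_{(a)}B^j\chi_S\|\Big).$$
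Here we used $\|B-2B_{(a)}\|=\|B\|\le1+\eta$.

Sum over $a$, using $\sum_aB_{(a)}=B$, (8) and (11). With $\Delta_k=\varphi_k(t)-\varphi_{k+1}(t)$, we get
$$(n-k)\Delta_k-k\Delta_{k-1}=2t\varphi_k(t)+O(t^2\eta^2)=2t+o(1).$$
The last step uses $\varphi_k(t)=1+O(rn^{-0.2})$, which follows from (10). Induction on $k$ gives $|\Delta_k|\le3t/n$, and then $n\Delta_k=2t+o(1)$. Hence
$$\log\varphi_k(t)-\log\varphi_{k+1}(t)=(2t+o(1))/n.$$
Subtract the case $t=r$ from the case $t=r+1$. Since $z_k=\varphi_k(r+1)/\varphi_k(r)+O(e^{-cr})$ by (10), this gives (9). ∎

### 3.4 Reduction to a small matrix

For $k\in\{0,1\}$, write $\tilde B=B/z_k$ and define
$$Y_t=\Big(\langle\chi_S,\tilde B^t(\tilde B-1)\chi_T\rangle\Big)_{|S|=|T|=k},\qquad\alpha_k=\varphi_k(2M)z_k^{-2M}=1+O(\eta).$$
Call $\lambda_1$ cluster $0$, and call $\lambda_2,\dots,\lambda_{n+1}$ cluster $1$.

**Proposition 7.** On $\Omega_1$, cluster $k$ lies within $O(dN^{-0.4})$ of $dz_k$. Up to an error $O(N^{-0.7})$, it equals the ordered spectrum of $dz_k(1+\alpha_k^{-1}Y_{2M})$. Part 3 of Theorem 1 holds on $\Omega_1$.

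*Proof.* Let $\mathcal E$ be the spectral subspace of $B$ for $[z_1-1/n,\infty)$, and let $\psi\in\mathcal E$ be a unit vector. Write $\psi_>$ for its projection onto the characters with $|S|>k_0$. By (4),
$$1-O(\eta)\le\langle\psi,B\psi\rangle\le1-\frac{2k_0}n\|\psi_>\|^2+O(\eta),$$
so $\|\psi_>\|=o(1)$.

For $2\le|S|\le k_0$, (10) gives $\|B^M(B-z_{|S|})\chi_S\|\le N^{-0.41}$. By (9), the operator $B^M(B-z_{|S|})$ is at least $N^{-o(1)}$ on $\mathcal E$. Hence $|\langle\psi,\chi_S\rangle|\le N^{-0.4}$. There are only $N^{o(1)}$ such sets $S$. So every unit vector of $\mathcal E$ is within $o(1)$ of $\operatorname{span}\{\chi_S:|S|\le1\}$, and $\dim\mathcal E\le n+1$.

Let $V$ be the matrix with columns $\tilde B^M\chi_S$, $|S|=k$. By (8) and (10), in operator norm,
$$V^*V=\alpha_kI+O(N^{-0.4}),\qquad(\tilde B-1)V=O(N^{-0.4}).$$
So $B$ has at least $\binom nk$ eigenvalues within $O(N^{-0.4})$ of $z_k$. By the dimension bound, these form exactly cluster $k$ divided by $d$. All other eigenvalues of $B$ are at distance at least $1/n$ from $z_k$.

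Let $\Pi$ be the spectral projection of the cluster. Then $\|(1-\Pi)V\|=O(nN^{-0.4})$. By polar decomposition, $\Pi V=V_0(\sqrt{\alpha_k}I+O(N^{-0.4}))$, where $V_0$ is an isometry onto $\operatorname{Ran}\Pi$. Since $\|(\tilde B-1)\Pi\|=O(N^{-0.4})$,
$$Y_{2M}=V^*(\tilde B-1)V=\alpha_kV_0^*(\tilde B-1)V_0+O(nN^{-0.8}).$$
This proves the eigenvalue statement.

Finally, a unit vector $\psi\in\operatorname{Ran}\Pi$ is within $O(nN^{-0.4})$ in $L^2$ of some $Vu$ with $|u|\le2$. By (5), $\|Vu\|_8\le N^{o(1)}$. Since $\|f\|_\infty\le N^{1/q}\|f\|_q$, we get $\|\psi\|_\infty\le N^{1/8+o(1)}$. Dividing by $\sqrt N$ proves part 3. ∎

## 4. The small matrix is almost Gaussian

For $k\in\{0,1\}$, define
$$X^{(k)}=dz_k\alpha_k^{-1}(Y_r-\mathbb EY_r),\qquad g_t^S=\tilde B^t(\tilde B-1)\chi_S\quad(|S|=k).$$
Thus $X^{(0)}$ is a number and $X^{(1)}$ is a symmetric $n\times n$ matrix. Both involve only walks of length at most $r+1$.

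**Lemma 8.** There are deterministic $\gamma^{(k)}$ such that whp cluster $k$ equals the ordered spectrum of $\gamma^{(k)}+X^{(k)}$, up to an error $e^{-cr}N^{-1/2}$.

*Proof.* Let $t\le2M$. On $\Omega_1$, (10) and $M=O(n)$ give $\|g_t^S\|_2\le Ce^{-ct}$. On $\Omega$, (5) gives $\|g_t^S\|_8\le n^6e^{6t/\log n}$. Use $\|g\|_4\le\|g\|_2^{1/3}\|g\|_8^{2/3}$ on $\Omega_1$, together with $\mathbb P(\Omega\setminus\Omega_1)\le e^{-cn}$. With a smaller $c$, this gives
$$[g_t^S]\le n^7e^{-ct}.$$

Put $E=\tilde B^e-\tilde B$. Resampling $e$ changes the $(S,T)$ entry of $Y_{t+1}-Y_t$ by
$$\langle(g_t^S)^e,E\chi_T\rangle+\sum_{i+j=t-1}\langle(g_i^S)^e,Eg_j^T\rangle+\langle\chi_S,Eg_t^T\rangle.$$
Apply (7) and sum over $r\le t<2M$. Each entry of $Y_{2M}-Y_r$ then satisfies the hypothesis of Lemma 5 with $s=n^Ce^{-cr}N^{-1/2}$.

Take $L=e^{cr/2}$. Whp every entry is within $e^{-cr/3}N^{-1/2}$ of its median. By symmetry, the matrix of medians can be taken to be a multiple of the identity, and $\mathbb EY_r$ is one too. Proposition 7 completes the proof. ∎

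Let $\sigma_0=v\sqrt{2n/N}$.

**Lemma 9.** For $|S|=|T|=k\le1$,
$$\mathbb E\big(X^{(k)}_{ST}-\langle\chi_S,W\chi_T\rangle\big)^2\le n^{-0.44}\sigma_0^2.$$

*Proof.* We first show that, for each fixed $q\ge2$,
$$\mathbb E|g_t^S(x)|^q\le C_q\eta^q\qquad(t\le r).\tag{12}$$
The value $g_0^S(x)$ is $O(\eta)$ plus $(dz_k)^{-1}$ times a signed sum of the $n$ centered weights at $x$. Since $nv^2\le C_0d$, Rosenthal's inequality gives (12) for $t=0$.

For $t\le r$, we have $g_t^S(x)=z_k^{-t}(B_0^tg_0^S)(x)$ unless the ball of radius $r$ about $x$ meets $H$. That event and $\Omega^c$ have probability at most $e^{-c\sqrt n}$, and always $|g_t^S|\le n^{r+2}$. So (12) follows from Lemma 4 and translation invariance.

Let $f=dz_kY_r(S,T)-\langle\chi_S,A\chi_T\rangle$. Then
$$f^e-f=\big\langle((\tilde B^e)^r-1)\chi_S,(A^e-A)\chi_T\big\rangle+\sum_{i+j=r-1}\big\langle(\tilde B^e)^i\chi_S,(A^e-A)g_j^T\big\rangle.$$
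Since $(\tilde B^i-1)\chi_S=\sum_{j<i}g_j^S$, (12) shows that $f^e-f=N^{-1}(w_e'-w_e)\zeta_e$, where $(\mathbb E|\zeta_e|^q)^{1/q}\le C_qr\eta$ for every fixed $q$. The weights are bounded, so Hölder's inequality gives
$$\mathbb E(f^e-f)^2\le C_qN^{-2}v^{2-2/q}r^2\eta^2.$$
Choose $q$ with $C_0/q<0.01$. The Efron–Stein inequality gives $\operatorname{Var}f\le n^{-0.46}\sigma_0^2$. As $\alpha_k=1+O(\eta)$ and $\operatorname{Var}\langle\chi_S,W\chi_T\rangle\le\sigma_0^2$, the lemma follows. ∎

A direct computation gives
$$\operatorname{Var}\langle\chi_S,W\chi_T\rangle=\Big(1-\frac{|S\triangle T|}n\Big)\sigma_0^2,\qquad\operatorname{Var}\big(\langle\chi_{\{a\}},W\chi_{\{a\}}\rangle-\langle1,W1\rangle\big)=\frac4n\sigma_0^2.$$
Define $\sigma_n^2=\operatorname{Var}X^{(1)}_{12}$. By Lemma 9,
$$\sigma_n\sim\sigma_0,\qquad\operatorname{Var}X^{(0)}\sim\sigma_n^2,\qquad\operatorname{Var}(X^{(1)}_{aa}-X^{(0)})=O(n^{-0.44}\sigma_n^2).\tag{13}$$

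**Lemma 10.** The vector $X=(X^{(0)},X^{(1)})$ can be coupled with a centered Gaussian vector $(G^{(0)},G^{(1)})$ of the same covariance, so that whp their Euclidean distance is at most $N^{-0.6}$.

*Proof.* Write $\Xi=\sqrt NX=\sum_x\xi_x$. Each $\xi_x$ is centered, depends only on the edges in the ball of radius $r+1$ about $x$, and satisfies $|\xi_x|\le N^{-1/2+o(1)}$. Let $Z$ be an independent centered Gaussian vector with the covariance of $\Xi$, and put $\Xi_s=\sqrt s\,\Xi+\sqrt{1-s}\,Z$.

Let $\phi$ have third directional derivatives bounded by $1$. Gaussian integration by parts gives
$$2\frac d{ds}\mathbb E\phi(\Xi_s)=s^{-1/2}\sum_x\mathbb E[\xi_x\cdot\nabla\phi(\Xi_s)]-\operatorname{Cov}(\Xi):\mathbb E\nabla^2\phi(\Xi_s).$$

Let $\theta_x$ be the sum of the $\xi_y$ with $y$ within distance $3r$ of $x$. Expand $\nabla\phi$ about $\Xi_s-\sqrt s\,\theta_x$, which is independent of $\xi_x$. In the resulting Hessian term, remove from the argument all $\xi_y$ with $y$ within distance $6r$ of $x$. The Hessian is then independent of $\xi_x\otimes\theta_x$. These balls contain $N^{o(1)}$ points, so
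$$s^{-1/2}\mathbb E[\xi_x\cdot\nabla\phi(\Xi_s)]=\mathbb E[\xi_x\otimes\theta_x]:\mathbb E\nabla^2\phi(\Xi_s)+O(N^{-3/2+o(1)}).$$
Since $\sum_x\mathbb E[\xi_x\otimes\theta_x]=\operatorname{Cov}(\Xi)$, we get $|\mathbb E\phi(\Xi)-\mathbb E\phi(Z)|\le N^{-1/2+o(1)}$.

Convolving a $1$-Lipschitz function with a Gaussian of width $u=N^{-1/6}$ changes it by $O(nu)$ and makes its third derivatives $O(u^{-2})$. The Wasserstein-1 distance between $\Xi$ and $Z$ is therefore at most $N^{-1/6+o(1)}$. Markov's inequality completes the proof. ∎

## 5. Comparison with the GOE

By translation symmetry, entries of $X$ with different values of $S\triangle T$ are uncorrelated. By permutation symmetry, the off-diagonal entries of $X^{(1)}$ have equal variances, and its diagonal is exchangeable. Consequently
$$G^{(1)}=\tfrac1n(\operatorname{tr}G^{(1)})I+\sigma_nG,\tag{14}$$
where $G$ has the following law. Its entries above the diagonal are independent standard normals. Its diagonal is independent of them, and is the projection of $\mathcal N(0,\beta^2I)$ onto the vectors of sum zero. By (13), $\beta=O(n^{-0.22})$.

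The next lemma shows that the small diagonal affects only the overall scale of the spectrum. Its proof shows that a single statistic accounts for the whole second moment of a likelihood ratio. This is the idea behind the small subgraph conditioning method of Robinson and Wormald [RW].

**Lemma 11.** If $\beta\to0$, then $G$ can be coupled with $(\mu_j)$ so that whp, for all $j$,
$$\lambda_j(G)=b(\mu_j-\bar\mu)+O(e^{-c\log^2n}),\qquad|b-1|\le(\log n)/n.$$
Here $\bar\mu=\frac1n\sum_j\mu_j$, and $b$ does not depend on $j$.

*Proof.* After adding a negligible independent diagonal matrix, we may assume $\beta\ge e^{-\log^2n}$.

Give the traceless symmetric matrices the inner product $\frac12\operatorname{tr}XY$. This space has dimension $\nu=n(n+1)/2-1$, and its standard Gaussian measure $\mathbb Q$ is the law of the traceless part of a GOE matrix. The matrix $G$ has covariance $I-a\Pi$, where $a=1-\beta^2/2$ and $\Pi$ projects onto the diagonal matrices.

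Let $O$ be independent and Haar distributed on $SO(n)$. Let $L$ be the density of $OGO^T$ with respect to $\mathbb Q$.

*Upper bound on $\mathbb E_{\mathbb Q}L^2$.* The densities of $\mathcal N(0,I-X)$ and $\mathcal N(0,I-Y)$ have inner product $\det(I-XY)^{-1/2}$ in $L^2(\mathbb Q)$. Therefore
$$\mathbb E_{\mathbb Q}L^2=\mathbb E\det(I-a^2KK^T)^{-1/2},\qquad K_{ij}=O_{ij}^2-\tfrac1n.$$
The singular values of $K$ lie in $[0,1]$, because $(O_{ij}^2)$ is doubly stochastic. Put $T_i=\operatorname{tr}(KK^T)^i$ and $\ell=-\log(1-a^2)\le3\log^2n$. For $y\in[0,1]$ we have $-\log(1-a^2y)\le y+\ell y^2$. Hence
$$\det(I-a^2KK^T)^{-1/2}\le\exp\big((T_1+\ell T_2)/2\big).\tag{15}$$

Since $\mathbb EO_{ij}^4=3/(n(n+2))$, we have $\mathbb ET_1\le2$. Next, $(KK^T)_{ij}=\sum_lO_{il}^2O_{jl}^2-1/n$. For $i=j$, its second moment is $O(n^{-2})$. For $i\ne j$, condition on row $i$ of $O$, and call it $u$. Row $j$ is then uniform on the unit sphere of $u^\perp$. The sum has conditional mean $(1-\sum u_l^4)/(n-1)$ and conditional variance $O(n^{-2}\sum u_l^4)$. So the second moment of $(KK^T)_{ij}$ is $O(n^{-3})$. Altogether, $\mathbb ET_2=O(1/n)$.

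The Schatten norms $T_1^{1/2}$ and $T_2^{1/4}$ of $K$ are $2$-Lipschitz functions of $O$ in the Hilbert–Schmidt metric. By concentration on $SO(n)$ [AGZ, §4.4], each exceeds its mean by $t$ with probability at most $2e^{-cnt^2}$. Thus (15) is at most $e+o(1)$ outside an event of probability $O(e^{-c\sqrt n})$. The same tail bound and $T_2\le T_1$ show that the right side of (15) has second moment $e^{O(\ell)}$. By Cauchy–Schwarz,
$$\mathbb E_{\mathbb Q}L^2\le e+o(1).$$

*The radial part.* Let $\bar L=\mathbb E_{\mathbb Q}[L\mid |X|]$ and $Z=(|X|^2-\nu)/\sqrt{2\nu}$. By the central limit theorem, $Z$ tends to $\mathcal N(0,1)$ under $\mathbb Q$ and to $\mathcal N(-1,1)$ under $L\,d\mathbb Q$. For bounded continuous $\phi$,
$$\big(\mathbb E_{\mathbb Q}[L\phi(Z)]\big)^2\le\mathbb E_{\mathbb Q}\bar L^2\;\mathbb E_{\mathbb Q}\phi(Z)^2.$$
Let $n\to\infty$, and then let $\phi(z)$ increase to $e^{-z}$. This gives $\liminf\mathbb E_{\mathbb Q}\bar L^2\ge e^3/e^2=e$.

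*Conclusion.* We obtain $\mathbb E_{\mathbb Q}(L-\bar L)^2=\mathbb E_{\mathbb Q}L^2-\mathbb E_{\mathbb Q}\bar L^2\to0$. Under $\bar L\,d\mathbb Q$, the direction $X/|X|$ is uniform, as it is under $\mathbb Q$. So $OGO^T$ can be coupled with a traceless GOE matrix so that whp the first is a positive multiple $b$ of the second. Both squared norms are $\nu+O(n)$ in probability, so $b=1+O(1/n)$ in probability. ∎

**Proof of Theorem 1.** Put $\gamma_n=\gamma^{(0)}$ and $g_n=\gamma^{(0)}-\gamma^{(1)}$. By (13), whp $\|X^{(k)}\|\le N^{-0.49}$. Comparing Lemma 8 with Proposition 7 gives $\gamma^{(k)}=dz_k+O(N^{-0.39})$. Thus $\gamma_n\sim d$, and $g_n\sim2m$ by (9).

Since $v^2\ge n^{-C_0}$, the errors in Lemmas 8 and 10 are at most $e^{-c\log^2n}\sigma_n$. Part 1 now follows from (13). Part 2 follows from (14) and Lemma 11, with $b_n=b$ and
$$a_n=\sigma_n^{-1}\big(\tfrac1n\operatorname{tr}G^{(1)}-G^{(0)}\big)-b\bar\mu.$$
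The first term of $a_n$ has standard deviation $O(n^{-0.22})$ by (13), and $\bar\mu$ has variance $2/n$. So $|a_n|\le n^{-1/5}$ whp. Part 3 was proved in Proposition 7. ∎

## 6. The Poisson phase

We now prove Theorem 2. As in [ADK, HM], we compare the top eigenvalues with those of balls around vertices of large degree. In this section inner products use counting measure, and $\tilde O$ hides powers of $\log n$. Write $d=np$ and $s=\sqrt{d/\kappa}$.

Stirling's formula gives $\kappa\sim n\log2/\log(1/p)$. The assumptions on $p$ therefore imply
$$\kappa\asymp n/\log n,\qquad d\le(1-\varepsilon/2)\sqrt\kappa,\qquad s\le n^{-1/5},\qquad\kappa s\ge n^{\varepsilon/3}.$$
The ratio $\nu_{k+1}/\nu_k$ equals $(n-k)p/((k+1)(1-p))$. It is at least $n^{-2}$ for $k\le\kappa$, and at most $n^{-1/3}$ for $k\ge\kappa-1$. Hence
$$\nu_{\kappa-j}\le n^{2j+2}\quad(j\ge-1),\qquad\nu_{\kappa-1}\to\infty,\qquad\sum_{k\ge\kappa+2}\nu_k\to0.\tag{16}$$

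Let $J=\lfloor n^{0.8}\rfloor$ and $U=\{x:\deg x\ge\kappa-J\}$. Two degrees are independent once their common edge, if any, is ignored. So (16) gives
$$\mathbb P(x\in U)\le N^{-1+o(1)},\qquad\mathbb P(x,y\in U)\le N^{-2+o(1)}\quad(x\ne y).\tag{17}$$
In particular, whp the points of $U$ are at mutual distance greater than $3r$.

Let $\Lambda_x$ be the top eigenvalue of $A$ restricted to the ball of radius $r$ about $x$.

### 6.1 The local eigenvalue

Condition on the edges at $x$, and suppose that $\deg x=k=\kappa-j$ with $-1\le j\le J$. Put $\ell=j+\log^4n$. Let $f=A\delta_x$ be the indicator of the $k$ vertices joined to $x$. Let $A'$ be the restriction of $A$ to the ball with $x$ removed; it is independent of the conditioning. Set $Y_i=\|A'^if\|^2$. The *level* of a vertex is its distance from $x$.

Each vertex at level $2$ has two cube neighbours at level $1$. Hence
$$Y_1=X+2X',\qquad X\sim\mathrm{Bin}(k(n-1),p),\qquad X'\sim\mathrm{Bin}\big(\tbinom k2,p^2\big).$$

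The variable $Y_2$ counts open walks whose levels are $(1,2,1,2,1)$ or $(1,2,3,2,1)$ and whose ends lie in the support of $f$. A step up has at most $n$ choices, and a step down has at most $3$. It follows that each edge lies in $O(n)$ possible walks, and that $\mathbb EY_2=O(\kappa d(1+d))$.

Let $\bar Y_i$ be the value of $\mathbb EY_i$ when $k=\kappa$. Let $y_*$ be the unique positive solution of
$$y_*=\kappa+\bar Y_1/y_*+\bar Y_2/y_*^2,$$
and define $c_*=y_*-\kappa$. Since $d^2\le\kappa$, we have $c_*=d+O(1)$.

**Lemma 12.** With conditional probability at least $1-n^{-3\ell}$, we have $\|A'\|^2\le n^{-0.1}\kappa$, and:

- if $j>\log^4n$, then $\Lambda_x^2\le\kappa+d-j/2$;
- if $j\le\log^4n$, then $\Lambda_x^2=k+c_*+s(\hat X+O(n^{-c}))$ and $\hat X=\tilde O(1)$, where $\hat X$ is $X$ standardized.

*Proof.* By the Chernoff and Bernstein inequalities, with failure probability at most $n^{-4\ell}$, all degrees in $A'$ are at most $6d+C\ell\log n$ and
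$$|X-\mathbb EX|\le C\big(\sqrt{\kappa d\ell\log n}+\ell\log n\big),\qquad|X'-\mathbb EX'|\le C\big(d\sqrt{\ell\log n}+\ell\log n\big).\tag{18}$$

Orient the edges of $A'$ towards $x$. Every out-degree is then at most $r$. The Schur test applied to the oriented matrix gives
$$\|A'\|^2\le K:=4r(6d+C\ell\log n)\le n^{-0.1}\kappa.$$

The ball contains a star with $k$ edges, so $y:=\Lambda_x^2\ge k$. The top eigenvector of the ball is therefore proportional to
$$\delta_x+(\Lambda_x-A')^{-1}f=\delta_x+\sum_{i\ge0}\Lambda_x^{-i-1}A'^if.\tag{19}$$
By bipartiteness, the eigenvalue equation at $x$ reads
$$y=k+\sum_{i\ge1}Y_i/y^i,\qquad\text{where }Y_i\le K^{i-1}Y_1\le K^ik.\tag{20}$$

Thus $y=k+(Y_1/k)(1+O(K/\kappa))$. By (18), $Y_1/k=d+o(\ell)$. Also $dK/\kappa=o(\ell)$, since $d^2\le\kappa$. Therefore
$$y=\kappa+d-j+o(\ell),$$
which proves the first case.

Now let $j\le\log^4n$. Then $y-y_*=\tilde O(1)$ and $K=\tilde O(1+d)$. Call a quantity *negligible* if it is $O(sn^{-c})$. Any $\tilde O((1+d)/\kappa)$ is negligible, because $d/\kappa=s^2$ and $\kappa s\ge n^{\varepsilon/3}$.

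By permutation symmetry, $\mathbb EY_i$ is a nonnegative combination of $k$ and $k(k-1)$, with coefficients independent of $k$. So $\mathbb EY_i=\bar Y_i(1+\tilde O(1/\kappa))$. We compare (20) term by term with the equation for $y_*$.

*The term $i=1$.* By (18), $Y_1-\bar Y_1=X-\mathbb EX+\tilde O(1+d)$ and $X-\mathbb EX=\tilde O(\kappa s)$. In particular $Y_1=O(\kappa d)$, and
$$Y_1/y-\bar Y_1/y_*=(X-\mathbb EX)/\kappa+\tilde O((1+d)/\kappa).$$

*The term $i=2$.* We use the following case of the Kim–Vu inequality [KV]. Let $Y$ be a multilinear polynomial of degree at most $4$, with nonnegative coefficients, in at most $n^4$ independent Bernoulli variables. Suppose all its derivatives of positive order have mean at most $E$. Then for $u>1$,
$$\mathbb P\Big(|Y-\mathbb EY|>Cu^4\sqrt{E\max(E,\mathbb EY)}\Big)\le Cn^{12}e^{-u}.$$

Take $Y=Y_2$, $E=O(n)$ and $u=\log^6n$. With failure probability at most $n^{-4\ell}$,
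$$\frac{|Y_2-\mathbb EY_2|}{s\kappa^2}=\tilde O\Big(\frac1{\kappa s}+\frac{\sqrt{n(1+d)}}\kappa\Big)=O(n^{-c}).$$
Also $\mathbb EY_2/y^2-\bar Y_2/y_*^2=\tilde O(\bar Y_2/\kappa^3)$. So $Y_2/y^2-\bar Y_2/y_*^2$ is negligible.

*The terms $i\ge3$.* Their sum is $O(Y_1K^2/\kappa^3)=\tilde O(s^2)$, which is negligible.

Hence $y-k-c_*=(X-\mathbb EX)/\kappa$ up to a negligible error. Finally, $\operatorname{Var}X=\kappa^2s^2(1+O(n^{-c}))$. ∎

Call $x\in U$ *good* if $\deg x\le\kappa+1$ and the conclusions of Lemma 12 hold. By (16), the expected number of points of $U$ that are not good is $o(1)$.

### 6.2 Poisson convergence

Let $\bar\Phi$ be the standard normal tail, so that
$$F(t)=\sum_k\nu_k\bar\Phi\big((t-k-c_*)/s\big).$$
Fix $u>0$, and define $t_u$ by $F(t_u)=u$. Since $\nu_{\kappa-1}\to\infty$, we have $t_u\ge\kappa-1+c_*$. We claim that
$$N\,\mathbb P(x\in U,\ \Lambda_x^2>t_u)\to u.\tag{21}$$

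Degrees $k\ge\kappa+2$ contribute $o(1)$ both to the left side and to $F(t_u)$. The same is true of degrees $k\le\kappa-2$. For the left side, this is because no good vertex of such a degree has $\Lambda_x^2>t_u$. For $F(t_u)$, the contribution is at most $\sum_{j\ge2}n^{2j+2}e^{-(j-1)^2/(2s^2)}=o(1)$.

For the three remaining degrees, $\nu_k\le n^4$ and $\operatorname{Var}X\ge n^c$. Cramér's moderate deviation theorem for the binomial law gives
$$\mathbb P\big(\hat X>b+O(n^{-c})\big)=(1+o(1))\bar\Phi(b),$$
uniformly for $b\le\log n$. For $b>\log n$, both tails are at most $n^{-10}$. With Lemma 12, this proves (21).

Let $I$ be a finite union of bounded intervals in $[0,\infty)$. The event $\{x\in U,\ F(\Lambda_x^2)\in I\}$ depends only on the ball of radius $r$ about $x$. By (21), the probabilities of these events sum to $|I|+o(1)$. The Chen–Stein bound [AGG] shows that their count is within
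$$C\sum_{\operatorname{dist}(x,y)\le2r}\Big(\mathbb P(x\in U)\mathbb P(y\in U)+1_{x\ne y}\,\mathbb P(x,y\in U)\Big)\le N^{-1+o(1)}$$
of a Poisson variable in total variation, where we used (17). Hence $\{F(\Lambda_x^2):x\in U\}$ converges to the rate-one Poisson process on $[0,\infty)$.

### 6.3 From the balls to the whole cube

Whp all points of $U$ are good and at mutual distance greater than $3r$. Work on this event. For $x\in U$, let $\psi_x$ be the vector (19), normalized. These vectors have disjoint supports, and
$$\psi_x=2^{-1/2}\big(\delta_x+\deg(x)^{-1/2}A\delta_x\big)+o(1).$$

Only the terms $i\ge r-1$ of (19) reach the boundary of the ball. Hence $\|(A-\Lambda_x)\psi_x\|\le\tau:=n^{-r/30}$. These residuals also have disjoint supports. Let $\Psi=\operatorname{span}\{\psi_x:x\in U\}$. Then $A$ is within $O(\tau)$ of the direct sum of $\operatorname{diag}(\Lambda_x)$ on $\Psi$ and the compression of $A$ to $\Psi^\perp$.

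To bound that compression, take a unit vector $g\perp\Psi$ and put
$$\phi=\sum_{x\in U}\frac{g(x)}{\psi_x(x)}\psi_x.$$
Then $\|\phi\|^2\le3$, and $g-\phi$ vanishes on $U$. Here $R=n^{1/4}\log^2n$, and Lemma 3(c) gives
$$\langle g-\phi,A(g-\phi)\rangle\le(\sqrt{\kappa-J}+R)(1+\|\phi\|^2).$$
Since every $\Lambda_x\ge\sqrt{\kappa-J}$, the left side is at least $\langle g,Ag\rangle+\sqrt{\kappa-J}\,\|\phi\|^2-O(\tau)$. Therefore
$$\langle g,Ag\rangle\le\sqrt{\kappa-J}+5R<\sqrt{\kappa-J/2}.$$

By Section 6.2, for each fixed $j$, whp the $j$ largest values of $\Lambda_x^2$ exceed $\kappa-1+c_*$. So $\lambda_1,\dots,\lambda_j$ equal the $j$ largest $\Lambda_x$ up to $O(\tau)$. By (16), $|F'|\le n^6$ on $[\kappa-\frac32+c_*,\infty)$. This transfers the Poisson limit to $F(\lambda_1^2),F(\lambda_2^2),\dots$.

The Poisson limit and the bound on $F'$ also show that, for fixed $j$, whp $\lambda_j$ is at distance at least $n^{-8}$ from every other eigenvalue. This is much larger than $\tau$. So the eigenvector of $\lambda_j$ is within $o(1)$ of the corresponding $\pm\psi_x$. This completes the proof of Theorem 2. ∎
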